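\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{The Universal Entropy of a Pair of Random Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the complete additive invariant of a pair of finite random variables, where i.i.d.\ copies of each variable may be recoded separately with a sublinear loss of information. It consists of the G\'acs--K\"orner common information, two private entropies, and one multiplicity for each prime source. The classification extends to any number of variables under a condition that holds for every distribution with full support. As consequences, we determine exactly when one correlated source can simulate another without losing mutual information, and we extend Ornstein's isomorphism theorem to pairs of correlated i.i.d.\ processes. The proof uses a new family of invariants, given by the singular values of the matrix $(P(x,y)^{1/2+\ii t})_{x,y}$. A limit of these invariants allows us to replace the logarithm by a valuation that detects a single prime.
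\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider $n$ independent copies of a finite random variable $X$. If we may recode them, losing or adding $o(n)$ bits, then all that remains of the distribution of $X$ is its entropy. In this sense entropy is universal: every additive quantity that survives such recodings factors through $H(X)$ \cite{gromov}. Li \cite{li} gave a categorical form of this principle. He characterized the Shannon entropy and the conditional entropy as universal arrows, and asked for the universal entropies of other kinds of objects.

The next object that information theory needs is a pair $(X,Y)$ of correlated random variables, held by two parties who can each recode only their own part. G\'acs and K\"orner \cite{gk} showed that $H(X)$, $H(Y)$ and $H(X,Y)$ do not describe such a pair. Many further invariants have been found since then. In this paper, we find a complete one.

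There are three evident ways to take a pair apart. We can separate the common part $C$ of $X$ and $Y$, and sort the samples by the value of $C$. We can separate the private randomness that each variable has beyond its minimal sufficient statistic. Finally, we can split what is left into independent factors. We call the pairs that cannot be taken apart further \emph{primes}. Our main result (Theorem~\ref{thm:main}) is that these three operations account for every asymptotic equivalence:

\medskip
\textit{The universal entropy of a pair of finite random variables consists of the entropy of the common part, the two private entropies, and the expected multiplicity of each prime. There is no relation among these coordinates.}
\medskip

The theorem covers all pairs, with no assumption of genericity or positivity. For three or more variables it covers a class of distributions that includes all those with full support. When $Y$ is a function of $X$, no primes occur and we recover $H(Y)$ and $H(X|Y)$.

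We give two applications. The first (Theorem~\ref{thm:sim}) describes the cases of asymptotic equality in the data processing inequality. It contains the G\'acs--K\"orner theorem as the case where the target is a common bit.

\medskip
\textit{Using private randomness and sublinear communication, one pair can simulate another of the same mutual information if and only if they have the same common entropy and the same prime multiplicities.}
\medskip

The second (Theorem~\ref{thm:iso}) is an isomorphism theorem.

\medskip
\textit{Two i.i.d.\ processes of pairs are isomorphic, by isomorphisms acting on the two components separately, if and only if they have the same universal entropy.}
\medskip

The difficulty is to show that different primes are independent. An error of $o(n)$ bits amounts to knowing the recoding only on a fraction $2^{-o(n)}$ of the sequences, which is too little for the usual arguments about unique factorization. We proceed in three steps. In Section~\ref{sec:phase}, we use the maximum principle to show that the entropy of the squared singular values of $(P(x,y)^{1/2+\ii t})_{x,y}$ is invariant for every real $t$. In Section~\ref{sec:star}, we apply this to nearly independent variables constructed from the source. For large $t$, the phases retain the exact multiplicative relations among the probabilities, however weak the dependence is. In the limit, $t\log$ can be replaced by the order of vanishing along an irreducible polynomial. In Section~\ref{sec:sep}, we find a polynomial that detects one prime and none of the others.

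\subsection{Previous Works}

Axiomatic characterizations of entropy include those of Acz\'el, Forte and Ng \cite{afn}, Baez, Fritz and Leinster \cite{bfl}, and Li \cite{li}. They concern one random variable or one measure-preserving map. Li derives universality from monotonicity, additivity and subadditivity. We use additivity and asymptotic invariance instead, following Gromov \cite{gromov}, who obtained entropy from a Grothendieck semigroup of probability spaces. Matveev and Portegies \cite{mp} developed this approach for diagrams of probability spaces, and Definition~\ref{def:equiv} is the vanishing of their asymptotic distance. For related monoids of resources, see Fritz \cite{fritz} and Vrana \cite{vrana}.

Known obstructions to converting one pair into another include the common informations of G\'acs--K\"orner \cite{gk} and Wyner \cite{wyner}, the maximal correlation \cite{wits}, hypercontractivity \cite{ag,ka}, the monotones of Wolf and Wullschleger \cite{ww} based on sufficient statistics, and the Gray--Wyner region and its extension \cite{gw,leg}. See \cite{stw} for a survey. To our knowledge, no family of invariants was known to be complete for pairs.

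Several of our tools have earlier sources. Conditionally independent copies are the basis of the copy lemma \cite{zy,dfz}, and they were iterated by Szegedy \cite{szegedy}. The matrix $(\sqrt{P(x,y)})_{x,y}$, which is our case $t=0$, appears in quantum sampling \cite{astvw}. Replacing the logarithm by another homomorphism is the idea behind the Dehn invariant and entropy modulo a prime \cite{leinster}. Our use of the maximum principle follows the pattern of complex interpolation. Lov\'asz \cite{lovasz} proved exact cancellation laws for finite structures by counting homomorphisms. Our irreducibility proof combines Newton polytopes \cite{gao} with the square-completion argument used for Cartesian products of graphs \cite{hik}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cl}
\textbf{Symbol} & \textbf{Description}\\ \hline
$\bP$, $\bP^{(n)}$ & A weighted source and its $n$-th realization\\
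$\approx$ & Asymptotic equivalence\\
$C$, $X_i^*$ & The common part and the minimal sufficient statistics\\
$m_Q$ & Expected multiplicity of the prime $Q$\\
$\bH$ & Universal entropy\\
$h_t$ & Phase entropy (Section~\ref{sec:phase})\\
$D_Q(x)$ & Star polynomial (Section~\ref{sec:star})\\ \hline
\end{tabular}
\medskip
\caption{Table of notations.}
\end{table}

\section{Preliminaries}

Logarithms are to base $2$, and $\ii=\sqrt{-1}$. Fix $k\ge2$. A \emph{source} $P$ is the distribution of a tuple $(X_1,\ldots,X_k)$ on a finite set $\cX_1\times\cdots\times\cX_k$, where every symbol of every alphabet $\cX_i$ has positive probability. We write $p_i$ for the distribution of $X_i$, and $X_{-i}$ for the tuple of the other variables. Sources are \emph{isomorphic} if they differ by a relabelling of each alphabet. A source is \emph{trivial} if its support is one point. In the product $P\otimes P'$, the $i$-th variable is $(X_i,X_i')$, where the two tuples are independent.

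A \emph{weighted source} is a finite formal sum $\bP=\sum_jr_jP_j$ with real $r_j\ge0$. Its $n$-th realization is $\bP^{(n)}=\bigotimes_jP_j^{\otimes\lfloor nr_j\rfloor}$. Functions of sources are extended linearly to weighted sources.

\begin{defn}[Asymptotic equivalence \cite{gromov,mp}]\label{def:equiv}
We write $\bP\approx\bP'$ if there are couplings of $(X_i)_i\sim\bP^{(n)}$ and $(X'_i)_i\sim\bP'^{(n)}$ with
\[
\sum_{i=1}^k\bigl(H(X_i|X_i')+H(X_i'|X_i)\bigr)=o(n).
\]
\end{defn}

This is an equivalence relation, since couplings can be glued. It is compatible with sums and scalar multiples, and $P\otimes P'\approx P+P'$.

The \emph{common part} $C$ of $P$ is the finest random variable that is a function of each $X_i$. Let $P_c$ be the source conditioned on $C=c$. We call a source \emph{connected} if, for every $i$, every function of $X_i$ that is almost surely a function of $X_{-i}$ is constant. We call $P$ \emph{regular} if every $P_c$ is connected, and we call a weighted source regular if its terms are. For $k=2$, \emph{every source is regular}. For any $k$, every source with full support is regular.

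A source is \emph{reduced} if, for every $i$, different symbols $x\in\cX_i$ give different conditional distributions of $X_{-i}$. In general, let $X_i^*$ be obtained from $X_i$ by merging symbols with the same conditional distribution, and let $P^*$ be the distribution of $(X_i^*)_i$. Merging such symbols in one alphabet does not affect which symbols of another alphabet are to be merged. Hence $P^*$ is reduced, and
\begin{equation}
P(x_1,\ldots,x_k)=P^*(x_1^*,\ldots,x_k^*)\prod_i\Pr(X_i=x_i\,|\,X_i^*=x_i^*).\label{eq:red}
\end{equation}
Note that $C$ is a function of each $X_i^*$.

\begin{defn}[Prime source]
A \emph{prime} is a nontrivial, connected, reduced source that is not isomorphic to a product of two nontrivial sources. Let $\mathcal P$ be the set of isomorphism classes of primes.
\end{defn}

For example, every dependent pair of binary variables without a common part is a prime. Factors of a connected reduced source are connected and reduced, so every such source is a product of primes.

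\section{The Universal Entropy}

Let $P$ be regular. For each $c$, choose a factorization of $P_c^*$ into primes, and let $\mu_Q(c)$ be the number of factors isomorphic to $Q$. Define
\[
m_Q(P)=\mathbb E[\mu_Q(C)],\qquad
\bH(P)=\Bigl(H(C),\ \bigl(H(X_i|X_i^*)\bigr)_{i\le k},\ \bigl(m_Q(P)\bigr)_{Q\in\mathcal P}\Bigr).
\]
We now state our main result. Its proof is completed in Section~\ref{sec:sep}.

\begin{thm}\label{thm:main}
The vector $\bH$ does not depend on the chosen factorizations. Two regular weighted sources are asymptotically equivalent if and only if they have the same $\bH$. The monoid of their equivalence classes is mapped isomorphically by $\bH$ onto
\[
\mathbb R_{\ge0}^{k+1}\oplus\bigoplus_{Q\in\mathcal P}\mathbb R_{\ge0}.
\]
Consequently, every additive and asymptotically invariant map from regular weighted sources to a commutative monoid factors uniquely through $\bH$.
\end{thm}

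The sufficiency part is elementary. Let $\mathsf G$ be the source in which all variables equal one fair bit. Let $\mathsf B_i$ be the source in which $X_i$ is a fair bit and the other variables are constant.

\begin{prop}[Normal form]\label{prop:normal}
For a regular source $P$ and any choice of factorizations,
\begin{equation}
P\approx H(C)\,\mathsf G+\sum_iH(X_i|X_i^*)\,\mathsf B_i+\sum_Qm_Q(P)\,Q.\label{eq:normal}
\end{equation}
\end{prop}

\begin{proof}
Suppose we have $n$ i.i.d.\ labels, and each position with label $a$ carries a fresh sample from a distribution $R_a$. Draw $\lfloor n\Pr(a)\rfloor$ samples from each $R_a$ in advance, independently of the labels. Use them in order, and draw more if they run out. The expected number of unused or additional samples is $O(\sqrt n)$. Hence, given the labels, the samples at the positions and the samples drawn in advance determine each other up to entropy $O(\sqrt n)$.

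By \eqref{eq:red}, we may apply this for each $i$ with labels $X_i^*$ and samples $X_i$. We then apply it to $P^*$ with labels $C$ and samples from $P_c^*$. This shows that $P$ is equivalent to the sum of $\sum_c\Pr(C=c)P_c^*$, a common variable with the distribution of $C$, and private variables of total entropy $H(X_i|X_i^*)$ for each $i$. By the asymptotic equipartition property, a single variable can be replaced by fair bits of the same entropy \cite{gromov,mp}.
\end{proof}

\section{Phase Entropies\label{sec:phase}}

We first replace asymptotic equivalence by a relation that is easier to propagate. In this section, the number of variables is arbitrary. Given sources $P,P'$ and partial injections $f_i$ from $\cX_i$ to $\cX_i'$, define the \emph{overlap}
\[
\beta=\sum_x\sqrt{P(x)P'(f(x))},
\]
where $f(x)=(f_i(x_i))_i$ and the sum is over the domain of $f$. Call $\bP$ and $\bP'$ \emph{linked} if there are partial injections for which $\bP^{(n)}$ and $\bP'^{(n)}$ have overlap at least $2^{-o(n)}$.

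\begin{lem}\label{lem:link}
Asymptotically equivalent weighted sources are linked.
\end{lem}

\begin{proof}
Take the couplings in Definition~\ref{def:equiv}. By Markov's inequality, there are integers $\Delta=2^{o(n)}$ such that, with probability at least $1/2$, all the conditional probabilities $\Pr(X_i|X_i')$ and $\Pr(X_i'|X_i)$ are at least $1/\Delta$. Join $x_i$ to $x_i'$ when both conditional probabilities are at least $1/\Delta$. This bipartite graph has maximum degree at most $\Delta$, so it is a union of $\Delta$ matchings by K\"onig's theorem. Hence some matchings $f_i$ satisfy $\Pr(X'=f(X))\ge\Delta^{-k}/2$. The probability that $X=x$ and $X'=f(x)$ is at most the geometric mean of the two marginal probabilities. Summing over $x$ proves the lemma.
\end{proof}

Consider three operations on a source: \emph{deleting} variables, \emph{grouping} several variables into one, and \emph{copying} a set of variables over a disjoint set $S$. The last operation adjoins a copy that has the same joint distribution with $S$ as the original, and is conditionally independent of all existing variables given $S$. These operations commute with $\otimes$, and we apply them to weighted sources term by term.

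\begin{lem}\label{lem:copy}
Applying the same operation to two linked weighted sources gives linked weighted sources.
\end{lem}

\begin{proof}
Grouping does not change the overlap. Deleting cannot decrease it, by the Cauchy--Schwarz inequality. For copying, it suffices to copy all variables outside $S$, and to use the same injections on the copies. Write $x=(a,b)$, where $a$ is the value on $S$, and let $\beta(a)=\sum_b\sqrt{P(a,b)P'(f(a),f(b))}$. The new overlap is
\[
\sum_a\frac{\beta(a)^2}{\sqrt{P(a)P'(f(a))}}\ \ge\ \frac{(\sum_a\beta(a))^2}{\sum_a\sqrt{P(a)P'(f(a))}}\ \ge\ \beta^2.\qedhere
\]
\end{proof}

\begin{defn}[Phase entropy]
Let $P$ be a source with two variables, and let $t\in\mathbb R$. Let $\Psi_t(P)$ be the matrix with entries $P(u,v)^{1/2+\ii t}$, taken to be $0$ outside the support. Its squared singular values sum to $1$. Their Shannon entropy is the \emph{phase entropy} $h_t(P)$.
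\end{defn}

For example, for two fair bits that differ with probability $\epsilon\in(0,1)$, the squared singular values are $\frac12\pm\sqrt{\epsilon(1-\epsilon)}\cos(t\ln\frac{1-\epsilon}{\epsilon})$.

\begin{thm}\label{thm:phase}
If the weighted two-variable sources $\bP$ and $\bP'$ are linked, then $h_t(\bP)=h_t(\bP')$ for every $t\in\mathbb R$.
\end{thm}

\begin{proof}
Take injections $f_1,f_2$ witnessing the link, and consider the entire function
\[
G_n(\omega)=\sum_{u,v}\bP^{(n)}(u,v)^{1/2+\omega}\;\bP'^{(n)}(f_1(u),f_2(v))^{1/2-\omega},
\]
where only terms with both probabilities positive are included. We have $G_n(0)\ge2^{-o(n)}$. By H\"older's inequality and injectivity, $|G_n|\le1$ on the strip $|\operatorname{Re}\omega|<1/2$.

The number $G_n(\ii t)$ is the Hilbert--Schmidt inner product of $\Psi_t(\bP'^{(n)})$ with $\Psi_t(\bP^{(n)})$, after the latter is multiplied on both sides by partial permutation matrices. For $|\eta|<1/2$, let $1/p=1/2+\eta$ and $1/q=1/2-\eta$. H\"older's inequality for Schatten norms gives
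\[
|G_n(\ii t)|\le\|\Psi_t(\bP^{(n)})\|_p\,\|\Psi_t(\bP'^{(n)})\|_q.
\]
Write $h_t^\alpha$ for the R\'enyi entropy of order $\alpha$ of the squared singular values. Then $\log\|\Psi_t\|_p=\eta h_t^{p/2}$ and $\log\|\Psi_t\|_q=-\eta h_t^{q/2}$. Since $\Psi_t$ turns products of sources into tensor products, we obtain, uniformly in $t$,
\[
\tfrac1n\log|G_n(\ii t)|\le\eta\bigl(h_t^{p/2}(\bP)-h_t^{q/2}(\bP')\bigr)+O(1/n).
\]

Suppose that $h_{t_0}(\bP)\ne h_{t_0}(\bP')$. For a small $\eta$ of the appropriate sign, the first term on the right is negative at $t_0$. By continuity in $t$, there are $c>0$ and a nondegenerate compact segment $J$ of the imaginary axis on which $|G_n|\le2^{-cn}$ for all large $n$. The two-constants theorem \cite[Section 4.3]{ransford} states that a holomorphic function bounded by $1$ on the strip and by $\epsilon$ on $J$ is bounded by $\epsilon^\kappa$ at $0$, where $\kappa>0$ depends only on $J$. Hence $G_n(0)\le2^{-\kappa cn}$, a contradiction.
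\end{proof}

\section{Stars and Valuations\label{sec:star}}

Fix a finite set $\mathcal S$ of pairwise nonisomorphic primes, and an integer $m$ at least as large as all their alphabets.

\subsection{Stars}

For any source and any $i$, define a Markov matrix $T_i$ on $\cX_i$ as follows. Starting from a value of $X_i$, draw $m$ conditionally independent samples of $X_{-i}$. Then draw a new value of $X_i$ from its posterior distribution given these samples.

\begin{lem}\label{lem:T}
For a prime in $\mathcal S$, the matrix $T_i$ is self-adjoint on $L^2(p_i)$, its eigenvalues lie in $(0,1]$, and the eigenvalue $1$ is simple.
\end{lem}

\begin{proof}
We have $T_i=E^*E$, where $E$ is the conditional expectation given the $m$ samples. The conditional distributions of $X_{-i}$ given $X_i=x$ are at most $m$ distinct probability vectors. Each can be separated from the others by a homogeneous polynomial of degree $m$, so their $m$-th tensor powers are linearly independent. Thus $E$ is injective. If $T_ig=g$, then $g(X_i)$ is a function of the samples. Taking all samples equal shows that $g(X_i)$ is a function of $X_{-i}$, so $g$ is constant.
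\end{proof}

A \emph{star} has $N$ \emph{leaves}. Leaf $\nu$ has a type $i(\nu)\le k$ and a length $\ell_\nu\ge1$. Draw a center $z\sim P$. Then, independently for each leaf, run $T_{i(\nu)}$ for $\ell_\nu$ steps starting from $z_{i(\nu)}$. The endpoints $x=(x_1,\ldots,x_N)$ have distribution
\[
W_\ell(x)=\sum_zP(z)\prod_\nu T_{i(\nu)}^{\ell_\nu}(z_{i(\nu)},x_\nu).
\]
We divide the leaves into two nonempty groups, and regard $W_\ell=W_\ell[P]$ as a source with two variables.

This source is obtained by the operations of Lemma~\ref{lem:copy}. Indeed, suppose the current endpoint $Z$ comes with a tuple $Y$ such that $(Z,Y)$ is distributed as $(X_i,X_{-i})$. Copy $Y$ over $Z$ a total of $m$ times, and then copy $Z$ over these $m$ copies. This performs one step of $T_i$, and any of the $m$ copies can serve as the next $Y$. By Lemma~\ref{lem:link}, Lemma~\ref{lem:copy} and Theorem~\ref{thm:phase},
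\begin{equation}
P\mapsto h_t(W_\ell[P])\ \text{ takes equal values on equivalent weighted sources.}\label{eq:inv}
\end{equation}
Its value is $1$ on $\mathsf G$, where all leaves are equal. Its value is $0$ on $\mathsf B_i$, where the leaves are independent.

\subsection{Star Polynomials}

Let $\Lambda\subseteq\mathbb R_{>0}$ be the multiplicative group generated by the eigenvalues of all the $T_i$, for all primes in $\mathcal S$. It is a free abelian group of finite rank. By approximating $-\log$ on a basis and clearing denominators, we can choose a homomorphism $w:\Lambda\to\mathbb Z$ with $w(\lambda)\ge1$ for every eigenvalue $\lambda<1$.

For a prime in $\mathcal S$, write the spectral decomposition as $T_i=\sum_\lambda\lambda E_\lambda$. For $x,z\in\cX_i$, define the polynomial
\[
f_x^z(s)=\frac1{p_i(x)}\sum_\lambda s^{w(\lambda)}E_\lambda(z,x).
\]
By Lemma~\ref{lem:T},
\begin{equation}
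f_x^z(0)=1,\qquad\sum_xp_i(x)f_x^z(s)=\sum_zp_i(z)f_x^z(s)=1.\label{eq:f}
\end{equation}
Let $L_i=\sum_\lambda w(\lambda)E_\lambda$. Since $T_i$ is invertible, $\sum_\lambda E_\lambda$ is the identity, and $\sum_\lambda s^{w(\lambda)}E_\lambda=\exp(L_i\ln s)$ near $s=1$. Therefore the order of vanishing of $f_x^z$ at $s=1$ is
\begin{equation}
d(x,z)=\min\{r\ge0:\ L_i^r(z,x)\ne0\}.\label{eq:d}
\end{equation}
The function $d$ is symmetric, and it vanishes exactly when $x=z$. Call $x$ and $z$ \emph{adjacent} if $d(x,z)=1$. The resulting graph on $\cX_i$ is connected, because the kernel of $L_i$ consists of the constants.

For $Q\in\mathcal S$ and a tuple $x$ of leaf symbols, define the \emph{star polynomial}
\[
D_Q(x)=\sum_zQ(z)\prod_\nu f_{x_\nu}^{z_{i(\nu)}}(s_\nu)\in\mathbb C[s_1,\ldots,s_N].
\]
By \eqref{eq:f}, it becomes $1$ when all but one of the variables are set to $0$. In particular,
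\begin{equation}
\text{every irreducible factor of }D_Q(x)\text{ involves at least two variables.}\label{eq:two}
\end{equation}

Let $F\in\mathbb C[s_1,\ldots,s_N]$ be irreducible, and let $\ord_F$ denote the multiplicity of $F$ as a factor. Consider the matrix with entries
\begin{equation}
\Bigl(\prod_\nu p_{i(\nu)}(x_\nu)\Bigr)^{1/2}\exp\bigl(\ii\ord_FD_Q(x)\bigr),\label{eq:limit}
\end{equation}
whose rows and columns are indexed by the symbols on the two groups of leaves. Let $\varphi_F(Q)$ be the entropy of its squared singular values.

\begin{prop}\label{prop:val}
Suppose that
\[
g\,\mathsf G+\sum_ib_i\mathsf B_i+\sum_{Q\in\mathcal S}m_QQ\ \approx\ g'\,\mathsf G+\sum_ib'_i\mathsf B_i+\sum_{Q\in\mathcal S}m'_QQ.
\]
Then $g=g'$. Moreover, $\sum_Q(m_Q-m_Q')\varphi_F(Q)=0$ for every star, every division of its leaves, and every $F$.
\end{prop}

\begin{proof}
By \eqref{eq:inv}, for all $t$ and $\ell$,
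\begin{equation}
g-g'+\sum_Q(m_Q-m_Q')\,h_t(W_\ell[Q])=0.\label{eq:rel}
\end{equation}
Let $\Delta_{Q,x}(\ell)=W_\ell[Q](x)/\prod_\nu p_{i(\nu)}(x_\nu)$. This tends to $1$ as $\min_\nu\ell_\nu\to\infty$. Taking this limit with $t=0$ gives $g=g'$.

Each $\Delta_{Q,x}$ lies in the real span $\mathcal R$ of the functions $\ell\mapsto\prod_\nu\lambda_\nu^{\ell_\nu}$, where $\lambda_\nu\in\Lambda$. These functions are linearly independent on every set $\{\min_\nu\ell_\nu\ge r\}$. Thus $\mathcal R$ is the group ring of $\Lambda^N$, which is an integral domain, and no nonzero element vanishes identically on such a set.

Call an integer vector $a=(a_{Q,x})$ an \emph{identity} if $\prod\Delta_{Q,x}^{a_{Q,x}}=1$ in the fraction field of $\mathcal R$. The substitution $\lambda^{\ell_\nu}\mapsto s_\nu^{w(\lambda)}$ is a ring homomorphism that sends $\Delta_{Q,x}$ to the nonzero polynomial $D_Q(x)$. Hence every identity satisfies
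\begin{equation}
\sum_{Q,x}a_{Q,x}\ord_FD_Q(x)=0.\label{eq:ord}
\end{equation}

Enumerate the integer vectors that are not identities. After clearing denominators, each gives a nonzero element of $\mathcal R$. Choose $\ell^{(r)}$, with all entries at least $r$, where the product of the first $r$ of these elements does not vanish. For large $r$, all $\Delta_{Q,x}(\ell^{(r)})$ are positive. Let $\Gamma_r$ be the closure of the one-parameter group
\[
\bigl\{\bigl(\Delta_{Q,x}(\ell^{(r)})^{\ii t}\bigr)_{Q,x}:\ t\in\mathbb R\bigr\}
\]
in the torus indexed by the pairs $(Q,x)$. The Fourier coefficient at $a$ of its Haar measure is $1$ if $\prod\Delta_{Q,x}(\ell^{(r)})^{a_{Q,x}}=1$, and is $0$ otherwise. For fixed $a$ and large $r$, it is therefore $1$ exactly when $a$ is an identity. Hence these measures converge weakly to the Haar measure of the annihilator $\Gamma$ of the identities. In particular, every point of $\Gamma$ is a limit of points of $\Gamma_r$.

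By \eqref{eq:ord}, the point $(\exp(\ii\ord_FD_Q(x)))_{Q,x}$ lies in $\Gamma$. So there are real numbers $t_r$ with
\[
\Delta_{Q,x}(\ell^{(r)})^{\ii t_r}\to\exp(\ii\ord_FD_Q(x))\quad\text{for all }Q,x.
\]
Up to phases on its rows and columns, the matrix $\Psi_{t_r}(W_{\ell^{(r)}}[Q])$ then converges to \eqref{eq:limit}. Taking the limit in \eqref{eq:rel} completes the proof.
\end{proof}

\section{Separating the Primes\label{sec:sep}}

We use the following standard facts about Newton polytopes (see \cite{gao}). The Newton polytope of a product is the Minkowski sum of the Newton polytopes of the factors. The face of a sum on which a linear functional is minimal is the sum of the corresponding faces. In particular, a vertex of the sum decomposes uniquely into points of the summands. These points are vertices, every vertex of a summand occurs in this way, and the coefficients at the vertices multiply.

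Let $Z\subseteq\mathbb C\setminus\{0\}$ consist of $1$ and all roots of the polynomials $f_x^z$, for all primes in $\mathcal S$. By \eqref{eq:f}, each $f_x^z$ is a product of powers of the factors $1-s/\zeta$ with $\zeta\in Z$.

Consider a prime $Q\in\mathcal S$ and a finite set of \emph{blocks}, where each block $b$ has a type $i(b)$ and a symbol $x(b)\in\cX_{i(b)}$. Introduce a variable $y_{b,\zeta}$ for each block $b$ and each $\zeta\in Z$. For $z\in\supp Q$, let $e(z)$ be the vector whose $(b,\zeta)$ coordinate is the order of $f_{x(b)}^{z_{i(b)}}$ at $\zeta$. Define
\[
M_Q(y)=\sum_zQ(z)\,y^{e(z)}.
\]

\begin{lem}\label{lem:irr}
Assume that every symbol of every type belongs to some block. Then the $e(z)$ are distinct vertices of the Newton polytope of $M_Q$, and $M_Q$ is irreducible as a Laurent polynomial over every field containing $\mathbb C$.
\end{lem}

\begin{proof}
For each $x\in\cX_i$, choose a block $b$ with this type and symbol, and let $\delta_x$ be the coordinate $(b,1)$. Then $\delta_x(e(z))=d(x,z_i)$. On the Newton polytope $\Pi$ of $M_Q$, the functional $\sum_i\delta_{z_i}$ is minimal only at $e(z)$. This proves the first claim.

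Suppose $M_Q=M_1M_2$, where neither factor is a monomial, and let $\Pi_1,\Pi_2$ be their Newton polytopes. Moving a monomial from one factor to the other, we may assume that every $\delta_x$ has minimum $0$ on both polytopes. Write the vertex decompositions as $e(z)=e^1(z)+e^2(z)$. Then
\begin{equation}
Q(z)=c_1(e^1(z))\,c_2(e^2(z)),\label{eq:coef}
\end{equation}
where $c_1,c_2$ are the coefficients of $M_1,M_2$. We will show that this is a factorization of the source.

\emph{Step 1: splitting the symbols.} Fix $i$, and set the variables of all other types to $1$. We obtain
\[
\sum_{x\in\cX_i}p_i(x)\,y^{e_i(x)}=\bar M_1\bar M_2,
\]
where $e_i(z_i)$ is the projection of $e(z)$ to the coordinates of type $i$. The Newton polytope on the left is the projection of $\Pi$. The Newton polytope of $\bar M_a$ is contained in the projection of $\Pi_a$, and it must equal this projection because the sums agree.

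Each $e_i(x)$ is a vertex, namely the unique minimizer of $\delta_x$. Write its decomposition as $x^1+x^2$, and call $x^1,x^2$ the \emph{components} of $x$. They determine $x$, and $e^a(z)$ projects to $z_i^a$. On the exponents of $\bar M_a$, the functional $\delta_x$ takes nonnegative integer values and vanishes only at $x^a$. Also,
\[
d(x,u)=\delta_x(u^1)+\delta_x(u^2).
\]
Therefore adjacent symbols differ in exactly one component.

\emph{Step 2: completing squares.} Suppose $x$ is adjacent to both $u$ and $v$, where $u$ differs from $x$ in the first component and $v$ in the second. We claim that there is a symbol $\tau$ with components $(u^1,v^2)$ that is adjacent to both $u$ and $v$.

The symbols $u,v$ differ in both components. Thus $L_i(u,v)=0$, and their only possible common neighbors are $x$ and $\tau$. If $L_i^2(u,v)=0$, then the nonzero term $L_i(u,x)L_i(x,v)$ must be cancelled by a second common neighbor, and the claim follows.

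Otherwise $d(u,v)=2$ by \eqref{eq:d}, so
\[
\delta_u(v^1)=\delta_u(v^2)=\delta_v(u^1)=\delta_v(u^2)=1.
\]
Consider the exponent $u^1+v^2$, on which $\delta_u$ equals $1$. Any other way of writing it as an exponent of $\bar M_1$ plus an exponent of $\bar M_2$ must have the form $\xi+u^2$, where $\xi=u^1+v^2-u^2$. We have $\delta_v(\xi)=1+0-1=0$, which would force $\xi=v^1=x^1$. However, $\delta_x(\xi)=1+1-0=2$, so this is impossible. Hence the monomial with exponent $u^1+v^2$ is not cancelled in $\bar M_1\bar M_2$, and $u^1+v^2=e_i(\tau)$ for a symbol $\tau$. This symbol has components $(u^1,v^2)$, and $d(u,\tau)=d(v,\tau)=1$. The claim follows.

\emph{Step 3: splitting the source.} The graph on $\cX_i$ is connected. By Step 2, a path between two symbols can be rearranged so that all changes of the first component come before all changes of the second. Hence every combination of a first component and a second component is a symbol.

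Take $z,z'\in\supp Q$, and let $\tau_i$ have components $(z_i^1,z_i'^{\,2})$. The nonnegative functional $\sum_i\delta_{\tau_i}$ vanishes at the point $e^1(z)+e^2(z')$ of $\Pi$. So it vanishes at a vertex, which means that $(\tau_i)_i\in\supp Q$. Thus, when symbols are identified with pairs of components, $\supp Q$ is the product of the vertex sets of $\Pi_1$ and $\Pi_2$. Both sets have more than one point. By \eqref{eq:coef}, $Q$ is a product of two nontrivial sources, a contradiction.
\end{proof}

Given $Q\in\mathcal S$, consider the star that has $m|Z|$ leaves of type $i$ for each $i$ and each symbol of the $i$-th alphabet of $Q$. Let $x^\circ$ be the tuple that assigns to each leaf its symbol.

\begin{lem}\label{lem:coprime}
The polynomial $D_Q(x^\circ)$ is not constant. If $Q'\in\mathcal S\setminus\{Q\}$ and $|\supp Q'|\le|\supp Q|$, then $D_Q(x^\circ)$ is coprime to $D_{Q'}(x')$ for every tuple $x'$.
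\end{lem}

\begin{proof}
Given $Q'$ and $x'$, group the leaves according to the triple $(i(\nu),x_\nu^\circ,x_\nu')$. The groups with at least $|Z|$ leaves will be our blocks. Each block has a symbol of $Q$ and a symbol of $Q'$. By the pigeonhole principle, every symbol of $Q$ belongs to some block. Call the leaves outside the blocks \emph{rare}, and let $K$ be an algebraic closure of the field of rational functions in their variables.

Consider the map
\[
(s_\nu)_{\nu\text{ not rare}}\ \mapsto\ y,\qquad y_{b,\zeta}=\prod_{\nu\in b}(1-s_\nu/\zeta).
\]
It is the finite surjection given by the elementary symmetric polynomials in each block, followed by an affine map. The affine map is surjective, by the Vandermonde determinant. Thus the whole map is surjective, and all its fibers have the same dimension. Under this map, $D_Q(x^\circ)$ and $D_{Q'}(x')$ are the pullbacks of
\[
A=\sum_zQ(z)\rho(z)\,y^{e(z)},\qquad A'=\sum_{z'}Q'(z')\rho'(z')\,y^{e'(z')},
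\]
where $\rho(z),\rho'(z')\in K$ are the products of the factors $f(s_\nu)$ over the rare leaves. Each rare leaf has the same $Q$-symbol as some block, so $A$ is obtained from $M_Q$ by rescaling the variables. By Lemma~\ref{lem:irr}, $A$ is an irreducible Laurent polynomial. The special case $Q'=Q$, $x'=x^\circ$ of this construction shows that $D_Q(x^\circ)$ is not constant.

Now suppose that $Q'$ is as in the statement, and that $F$ is a common irreducible factor. If $F$ involved only rare variables, it would divide each $\rho(z)$, since the pullbacks of the $y^{e(z)}$ are linearly independent. This would contradict \eqref{eq:two}. Hence $F$ defines a hypersurface over $K$. Again by \eqref{eq:two}, no component of it is a hyperplane $s_\nu=\zeta$. The image of a component has codimension at most one, lies in $\{A=A'=0\}$, and is not contained in the union of the coordinate hyperplanes. Therefore $A$ divides $A'$ as a Laurent polynomial.

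The Newton polytope of $A$ is thus a summand of that of $A'$. The former has $|\supp Q|$ vertices, and the latter has at most $|\supp Q'|\le|\supp Q|$. It follows that the $e'(z')$ are distinct vertices, and that vertex decomposition gives a bijection $\sigma:\supp Q'\to\supp Q$. For a block $b$ with triple $(i,u,u')$, compare the faces on which the coordinate $(b,1)$ is minimal. We obtain
\[
\sigma\{z':\ z'_i=u'\}=\{z:\ z_i=u\}.
\]
Every $u$ occurs in a block, so the sets on the left cover $\supp Q'$. Hence every symbol of $Q'$ occurs in a block, and $\sigma$ is induced by bijections between the alphabets.

Lemma~\ref{lem:irr} now applies to $A'$ as well, so $A'/A$ is a monomial with a coefficient in $K$. Hence the ratio $Q'(z')\rho'(z')/\bigl(Q(\sigma z')\rho(\sigma z')\bigr)$ does not depend on $z'$. Setting the rare variables to $0$ turns $\rho$ and $\rho'$ into $1$. We conclude that $Q'(z')=Q(\sigma z')$. So $Q$ and $Q'$ are isomorphic, a contradiction.
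\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:normal}, it suffices to show that two equivalent normal forms, written as in Proposition~\ref{prop:val}, have the same coefficients. That proposition gives $g=g'$.

Suppose $m_Q\ne m_Q'$ for some prime, and choose such a $Q$ with the largest support. Take the star in Lemma~\ref{lem:coprime}, and an irreducible factor $F$ of $D_Q(x^\circ)$. By \eqref{eq:two}, $F$ involves two variables $s_\nu$ and $s_{\nu'}$. Divide the leaves into $\{\nu\}$ and the rest.

For every other prime $Q'$ with $m_{Q'}\ne m'_{Q'}$, Lemma~\ref{lem:coprime} shows that $\ord_FD_{Q'}(x')=0$ for all $x'$. The matrix \eqref{eq:limit} then has rank one, and $\varphi_F(Q')=0$.

We claim that $\varphi_F(Q)>0$. Let $\Phi(x)=\ord_FD_Q(x)$. By \eqref{eq:f}, the average of $D_Q(x)$ over $x_\nu\sim p_{i(\nu)}$ is a nonzero polynomial that does not involve $s_\nu$. It is therefore not divisible by $F$. Hence, whatever the other symbols are,
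\begin{equation}
\min_{x_\nu}\Phi(x)=0,\qquad\text{and likewise}\qquad\min_{x_{\nu'}}\Phi(x)=0.\label{eq:min}
\end{equation}
If \eqref{eq:limit} had rank one, then, since $\Phi$ is integer-valued and $\pi$ is irrational, $\Phi$ would be a function of $x_\nu$ plus a function of the other symbols. By the first equality in \eqref{eq:min}, the latter function would be constant. The second equality would then give $\Phi=0$, although $\Phi(x^\circ)>0$. This proves the claim.

Proposition~\ref{prop:val} now gives $m_Q=m_Q'$, a contradiction. So all the prime multiplicities agree. Finally, $H(X_i)$ is an asymptotic invariant, and this gives $b_i=b_i'$. The map $\bH$ is onto because it sends $\mathsf G$, the $\mathsf B_i$ and the primes to the coordinate vectors.
\end{proof}

\section{Simulation and Isomorphism}

\subsection{Simulation Without Loss of Mutual Information}

Let $k=2$. We say that $\bP$ \emph{simulates} $\bP'$ if two parties holding $(X,Y)\sim\bP^{(n)}$ can produce outputs within total variation distance $o(1)$ of $\bP'^{(n)}$. They may use private randomness and exchange $o(n)$ bits interactively. Write $I(\bP)$ for the mutual information, which cannot increase under simulation.

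\begin{thm}\label{thm:sim}
Assume $I(\bP)=I(\bP')$. Then $\bP$ simulates $\bP'$ if and only if they have the same $H(C)$ and the same $m_Q$ for every prime $Q$. In that case, $\bP'$ also simulates $\bP$.
\end{thm}

For $I(P),I(P')>0$, it follows that $P$ simulates $P'$ at the rate $I(P)/I(P')$ exactly when the two vectors $(H(C),(m_Q)_Q)$ are proportional. The proof uses a stability property of minimal sufficient statistics.

\begin{lem}\label{lem:suff}
Let $(X,Y)\sim\bP^{(n)}$, where all terms of $\bP$ are reduced. If $I(X;Y|V)+I(V;Y|X)=o(n)$ for some random variables $V$, then $H(X|V)=o(n)$.
\end{lem}

\begin{proof}
First consider one sample $(X_0,Y_0)$ of a reduced source, and any random variable $U$. The quantities $H(X_0|U)$, $I(X_0;Y_0|U)$ and $I(U;Y_0|X_0)$ are expectations of nonnegative continuous functions of the conditional distribution of $(X_0,Y_0)$ given $U$. These functions are the entropy of $X_0$, the mutual information, and the conditional divergence from the original channel from $X_0$ to $Y_0$. Since the source is reduced, the first vanishes wherever the other two do. By compactness, for each $\epsilon>0$ there is $\kappa$ such that, for all $U$,
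\[
H(X_0|U)\le\epsilon+\kappa\bigl(I(X_0;Y_0|U)+I(U;Y_0|X_0)\bigr).
\]
Now index the samples by $j$, and let $U_j=(V,X_{<j},Y_{<j})$. The chain rule and the independence of the samples give
\[
\sum_jI(X_j;Y_j|U_j)\le I(X;Y|V),\qquad\sum_jI(U_j;Y_j|X_j)\le I(V;Y|X).
\]
Hence $\sum_jH(X_j|U_j)=o(n)$, and so $H(X,Y|V)\le H(Y|X)+o(n)$. Subtracting $H(Y|X,V)=H(Y|X)-o(n)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
By \eqref{eq:red}, a source and its reduction simulate each other. So we may assume that all terms are reduced.

Suppose the invariants agree. The steps in Proposition~\ref{prop:normal} can be performed in either direction by a simulation. Both parties know $C$, so they can sort or interleave the samples themselves. Any missing samples, of which there are $o(n)$ with high probability, can be generated by one party and communicated. The same holds for the $o(n)$ extra bits needed to convert the common variable. Thus both sources simulate, and are simulated by, the same normal form.

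Conversely, suppose $\bP$ simulates $\bP'$. Couple the outputs with $(X',Y')\sim\bP'^{(n)}$ so that they agree with probability $1-o(1)$. The bound on communication and Fano's inequality give
\[
I(X';Y,Y'|X)+I(Y';X,X'|Y)=o(n).
\]
In particular, $I(X';Y|X)$ and $I(X';Y'|X)$ are $o(n)$. Moreover,
\[
I(X';Y)\ge I(X';Y')-o(n),\qquad I(X;Y')\le I(X;Y)+o(n).
\]
Since $I(X;Y)=I(X';Y')+O(1)$, we obtain
\begin{align*}
I(X;Y|X')&=I(X;Y)+I(X';Y|X)-I(X';Y)=o(n),\\
I(X;Y'|X')&=I(X;Y')+I(X';Y'|X)-I(X';Y')=o(n).
\end{align*}
Apply Lemma~\ref{lem:suff} to $(X,Y)$ with $V=X'$, and to $(X',Y')$ with $V=X$. This gives $H(X|X')+H(X'|X)=o(n)$. The same argument applies to $Y$ and $Y'$. Hence $\bP\approx\bP'$, and Theorem~\ref{thm:main} completes the proof.
\end{proof}

\subsection{Isomorphism of Correlated Processes}

We return to general $k$. Call $P^{\mathbb Z}$ and $P'^{\mathbb Z}$ \emph{componentwise isomorphic} if there are shift-commuting measure isomorphisms from $p_i^{\mathbb Z}$ to $p_i'^{\,\mathbb Z}$, one for each $i$, whose product carries $P^{\mathbb Z}$ to $P'^{\mathbb Z}$.

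\begin{thm}\label{thm:iso}
For regular sources $P$ and $P'$, the processes $P^{\mathbb Z}$ and $P'^{\mathbb Z}$ are componentwise isomorphic if and only if $\bH(P)=\bH(P')$.
\end{thm}

We use two known results. Ornstein's theorem \cite{ornstein} states that finite-alphabet i.i.d.\ processes of equal entropy are isomorphic. The following is a special case of Thouvenot's relative theory \cite{thouvenot} (see also \cite{austin}). If $(V_j)$ is a finite-alphabet i.i.d.\ process and $V_j^*$ is a fixed function of $V_j$, then $(V_j)$ has an i.i.d.\ factor of entropy $H(V_0|V_0^*)$ that is independent of $(V_j^*)$ and, together with it, generates $(V_j)$.

\begin{proof}
Given a componentwise isomorphism, approximate its components and their inverses by finite sliding-block codes. By Fano's inequality, the induced coupling of the first $n$ samples satisfies Definition~\ref{def:equiv}. Hence $\bH(P)=\bH(P')$ by Theorem~\ref{thm:main}.

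Conversely, assume $\bH(P)=\bH(P')$. Apply Thouvenot's theorem to each component. By \eqref{eq:red}, the resulting i.i.d.\ factors are independent of each other and of the reduced process. They can be matched with those of $P'$ by Ornstein's theorem. So we may assume that $P$ and $P'$ are reduced.

Use Ornstein's theorem again to identify the processes $(C_j)$ and $(C_j')$, which every component can read. Given this process, $P^{\mathbb Z}$ consists of independent samples of primes, with $\mu_Q(C_j)$ slots for $Q$ at time $j$. The process $P'^{\mathbb Z}$ has $\mu'_Q(C'_j)$ such slots. Both kinds of slots have density $m_Q$.

For $r=0,1,-1,2,-2,\ldots$ in turn, and for all $j$, match as many free slots of the first kind at time $j$ as possible with free slots of the second kind at time $j+r$, in a fixed order. The two kinds of unmatched slots have equal densities. If this density were positive, then by ergodicity both kinds would occur in almost every orbit, and some pair of them would have been matched. So we obtain a shift-equivariant bijection between the slots, depending only on the common process. Moving the samples along it gives the required isomorphism.
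\end{proof}

\section{Conclusion and Discussions}

We have determined the universal entropy of a pair of finite random variables, and of regular sources with any number of variables. Asymptotic recoding reduces common randomness and private randomness to their entropies, but it preserves every prime up to relabelling. The same invariant determines lossless simulation and componentwise isomorphism.

For regular sources with rational probabilities, asymptotic equivalence is therefore decidable. The primes are found by a finite search, and the entropies are rational combinations of logarithms of prime numbers. In contrast, membership in the closure of the entropy cone is undecidable \cite{yashfe}.

Our proof does not cover irregular sources with three or more variables, such as $(X,Y,X\oplus Y)$ for independent fair bits. There the chains $T_i$ do not mix, and we expect the classification to involve algebraic structures such as modules and groups. We have also classified only equivalence, and not the optimal rates of conversions that lose information. It would be interesting to know how those rates depend on the prime multiplicities, and whether the valuations of Section~\ref{sec:star} have a counterpart for quantum states, where conditionally independent copies are not available in the same form.

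\end{document}
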